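\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[body={15cm,21.5cm},centering]{geometry}

\theoremstyle{plain}
\newtheorem{theor}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\theoremstyle{definition}
\newtheorem{defin}[lem]{Definition}
\newtheorem{rem}[lem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\E}{\mathbb E}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\e}{\varepsilon}
\newcommand{\Aa}{\boldsymbol a}
\newcommand{\Bb}{\boldsymbol b}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\Ld}{\operatorname{L}}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\lra}{\leftrightarrow}
\newcommand{\step}[1]{\medskip\noindent\textit{Step} #1.}

\title[Stochastic homogenization at the rate of the ergodic theorem]{Stochastic homogenization\\at the rate of the ergodic theorem}
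\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study linear elliptic equations in divergence form with stationary random coefficients, assuming only that spatial averages of local functions of the medium converge at an algebraic rate $\beta>0$. No independence, Gaussian structure or functional inequality is required. We prove that macroscopic observables fluctuate at order at most $\e^\beta$, that two-scale expansions are accurate to order $\beta$, and that a pathwise description by stationary commutator fields is accurate to order $2\beta$. Conversely, the exponent of the ergodic theorem is the best one that homogenization can have. Scaling limits of local functions, Gaussian or not, pass to the solution. As an application, we treat the planar two-phase conductor given by the critical Ising model: its homogenization error, divided by $\e^{1/8}$, converges to a linear functional of the Ising magnetization field. The proof rests on an exact renormalization identity and uses no elliptic regularity theory.
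\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{General overview}
Consider a probability space $(\Omega,\mathbb P)$ with a measurable measure-preserving action $(\tau_x)_{x\in\R^d}$. We identify a random variable $F$ with the stationary field $F(x)=F\circ\tau_x$. Let $\Aa$ be a stationary field of real $d\times d$ matrices with
\begin{equation}\label{eq:ell}
|(\Id-\Aa)e|\le\kappa|e|\quad\text{for all $e\in\R^d$},\qquad 0<\kappa<1.
\end{equation}
This is a normalization and not a smallness condition: if $|\Aa e|\le|e|$ and $e\cdot\Aa e\ge\lambda|e|^2$, then $\lambda\Aa$ satisfies~\eqref{eq:ell} with $\kappa^2=1-\lambda^2$. For deterministic $f,g\in H^\infty(\R^d)^d$, let $\nabla u_\e\in\Ld^2(\R^d)^d$ and the observable $X_\e$ be defined by
\begin{equation}\label{eq:pde}
-\nabla\cdot\Aa(\tfrac\cdot\e)\nabla u_\e=\nabla\cdot f,\qquad X_\e:=\int_{\R^d}g\cdot\nabla u_\e .
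\end{equation}
We write $\nabla\varphi$ for the matrix of corrector gradients and $\bar\Aa=\E[\Aa(\Id+\nabla\varphi)]$ for the homogenized matrix. The homogenized solutions solve $-\nabla\cdot\bar\Aa\nabla\bar u=\nabla\cdot f$ and $-\nabla\cdot\bar\Aa^*\nabla\bar v=\nabla\cdot g$.

The convergence of $X_\e$ to $\int g\cdot\nabla\bar u$ needs nothing but the ergodic theorem~\cite{Kozlov,PV}. Optimal rates have required much more. One approach uses functional inequalities~\cite{GO1,GNO}. Another uses a finite range of dependence~\cite{AKM,GO2}. At the level of first-order correctors, Armstrong and Kuusi~\cite{AK} extended the second approach to a general mixing condition, concentration for sums, with sharp stochastic integrability. Almost periodic media have a separate theory~\cite{AGK}.

The theory of fluctuations is more restricted still. Following the central limit theorem of Gu and Mourrat~\cite{GuM}, Duerinckx, Gloria and Otto~\cite{DGO1} showed that $X_\e-\E[X_\e]$ is pathwise close to an average of the standard homogenization commutator
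\[\Xi:=(\Aa-\bar\Aa)(\Id+\nabla\varphi).\]
Our starting point is the higher-order theory of Duerinckx and Otto~\cite{DO}, for Gaussian ensembles with integrable correlations. There, two-scale expansions describe oscillations to order $\frac d2$ (see also~\cite{Gu}), and higher-order commutators describe $X_\e-\E[X_\e]$ to order~$d$. The mean was described to any order below $d$ in~\cite{D}. Gaussian ensembles with long-range correlations were treated at leading order in~\cite{DGO2,DFG}. These pathwise results rely on a differential calculus on the probability space. The non-Gaussian limits for~\eqref{eq:pde} that we know from the literature concern $d=1$, where the equation can be solved explicitly~\cite{GuBal}.

We show that a rate in the ergodic theorem is enough for this whole picture. If averages of local functions of the medium converge with exponent $\beta$, then the orders $\frac d2$ and $d$ become $\beta$ and $2\beta$. The hypothesis only involves the translates of one function at a time, and it does not imply mixing. It can be checked for models of statistical mechanics at their critical point.

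The mechanism is the following. We solve the equation on wavelengths below~$r$ only. This produces a coarse-grained operator whose dependence on $\Aa$ has range about $r$. Let $\omega(r)$ be the size of its fluctuations at wavelength $r$. We then solve on the wavelengths between $r$ and $R$, expanding around the expectation of that operator. Up to small losses, this gives
\begin{equation}\label{eq:idea}
\omega(R)\lesssim\omega(r)^2+(r/R)^\beta\,\omega(r),
\end{equation}
which drives $\omega(R)$ to $R^{-\beta}$. Since the expectation is kept as an exact nonlocal operator, no systematic error appears in~\eqref{eq:idea}. For this reason, large values of $\beta$ need no higher-order regularity theory.

Several ingredients have precedents. A quadratic defect between scales is central in~\cite{AKM}, and locality relative to the size of fluctuations is central in~\cite{GO2}. Working with an exact averaged operator goes back to Conlon and Naddaf~\cite{CN}, Sigal, and Bourgain~\cite{Bourgain}; see~\cite{DLP}. Eliminating frequencies shell by shell is in the spirit of spectral renormalization~\cite{BFS}. Analyticity in the contrast is classical~\cite{GP}.

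\subsection{Main results}
Fix a radial $\chi\in C_c^\infty(B_2)$ with $0\le\chi\le1$ and $\chi=1$ on $B_1$. The operator $\Pi_R:=\chi(-iR\nabla)$ is a smooth average at scale $R$, and it acts on stationary fields by convolution. Let $\F_r:=\sigma(\Aa|_{B_r})$. A random variable is \emph{local} if it is $\F_r$-measurable for some $r$. We write $\|\cdot\|_p$ for the norm of $\Ld^p(\Omega)$, and $N_p(F):=\|F-\E[F]\|_p$.

Our hypothesis involves two exponents $0<\beta\le\alpha<2\beta$. We assume that for every $2\le p<\infty$ there are $p\le q<\infty$ and $C_p<\infty$ such that
\begin{equation}\label{eq:E}\tag{E}
N_p(\Pi_RF)\le C_p\,r^\alpha R^{-\beta}\|F\|_q\qquad\text{for all $1\le r\le R$ and $F\in\Ld^\infty(\F_r)$}.
\end{equation}
The scale-invariant case is $\alpha=\beta$. It holds with $\beta=\frac d2$ under a finite range of dependence, and with every $\beta$ for randomly shifted periodic media. In Section~\ref{sec:crit} we prove it with $\beta=\frac d2-1$ for measurable functions of the lattice Gaussian free field, and with $\beta=\frac18$ for the critical planar Ising model.

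Given matrices $\bar\Aa^\gamma$ indexed by multi-indices $|\gamma|<2\beta$, with $\bar\Aa^0=\bar\Aa$, we define higher-order homogenized solutions as in~\cite{DO}. Namely, $\bar u_\e:=\sum_{0\le k<2\beta}\e^k\tilde u^k$, where $\tilde u^0:=\bar u$ and
\begin{equation}\label{eq:hom}
-\nabla\cdot\bar\Aa\nabla\tilde u^k=\nabla\cdot\sum_{1\le|\gamma|\le k}\bar\Aa^\gamma\partial^\gamma\nabla\tilde u^{k-|\gamma|}.
\end{equation}
Replacing $f$ by $g$ and $\bar\Aa^\gamma$ by $(-1)^{|\gamma|}(\bar\Aa^\gamma)^*$ defines $\bar v_\e$. We set $\mu_s(\e):=\e^s$ for $s\notin\N$, and $\mu_s(\e):=\e^s|\!\log\e|$ for $s\in\N$.

\begin{theor}\label{th:main}
Assume~\eqref{eq:ell} and~\eqref{eq:E}. There exist matrices $\bar\Aa^\gamma$ and centered stationary matrix fields $\Xi^\gamma$ with finite moments of all orders, for $|\gamma|<2\beta$, and stationary matrix fields $\psi^\gamma\in\Ld^2(\Omega)$, for $|\gamma|<\beta$. They satisfy $\bar\Aa^0=\bar\Aa$ and $\psi^0=\Id+\nabla\varphi$, and the following hold for all $f,g\in H^\infty(\R^d)^d$, $1\le p<\infty$ and $0<\e\le\frac12$.
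\begin{enumerate}[(i)]
\item \emph{Size of fluctuations:} $N_p(X_\e)\lesssim\e^\beta$.
\smallskip\item \emph{Oscillations to order $\beta$:}
\[\Big\|\nabla u_\e-\sum_{|\gamma|<\beta}\e^{|\gamma|}\psi^\gamma(\tfrac\cdot\e)\,\partial^\gamma\nabla\bar u_\e\Big\|_{\Ld^2(\R^d\times\Omega)}\lesssim\mu_\beta(\e).\]
\item \emph{Pathwise description to order $2\beta$:}
\[\Big\|X_\e-\int_{\R^d}g\cdot\nabla\bar u_\e-\sum_{|\gamma|<2\beta}\e^{|\gamma|}\int_{\R^d}\nabla\bar v_\e\cdot\Xi^\gamma(\tfrac\cdot\e)\,\partial^\gamma\nabla\bar u_\e\Big\|_p\lesssim\mu_{2\beta}(\e).\]
\item \emph{Reduction to local fields:} For $0<\delta<1\wedge(2\beta-\alpha)$,
\[N_p\Big(X_\e-\int_{\R^d}\nabla\bar v\cdot\Xi^0(\tfrac\cdot\e)\nabla\bar u\Big)\lesssim\e^{\beta+\delta}.\]
Moreover, there are bounded local matrix fields $F_k$ such that
\[\lim_{k\uparrow\infty}\ \sup_{R>0}R^\beta N_p\big(\Pi_R(\Xi^0-F_k)\big)=0.\]
\end{enumerate}
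The constants depend only on $d,\kappa,p,\delta$, the data of~\eqref{eq:E}, and finitely many Sobolev norms of $f$ and $g$.
\end{theor}

The fields $\Xi^\gamma$ play the role of the higher-order standard commutators of~\cite{DO}. At leading order $\Xi^0$ is equivalent to $\Xi$; see Remark~\ref{rem:Xi}. The next statement says that the ergodic theorem and homogenization have the same critical exponent.

\begin{cor}\label{cor:iff}
Let $Z$ be any stationary random field, let $\G_r:=\sigma(Z|_{B_r})$, and let $\beta_0\in(0,\infty]$. The following are equivalent.
\begin{enumerate}[(a)]
\item For all $0<\beta<\beta_0$ and $p<\infty$, we have $N_p(\Pi_RF)\lesssim(r/R)^\beta\|F\|_\infty$, uniformly in $1\le r\le R$ and $F\in\Ld^\infty(\G_r)$.
\item For all $0<\beta<\beta_0$, $p<\infty$, $\kappa<1$ and $f,g\in H^\infty(\R^d)^d$, we have $N_p(X_\e)\lesssim(r\e)^\beta$, uniformly in $r\ge1$, $\e>0$, and $\G_r$-measurable $\Aa$ satisfying~\eqref{eq:ell}.
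\end{enumerate}
\end{cor}

Item~(iv) reduces limit theorems for the equation to limit theorems for the medium.

\begin{cor}\label{cor:transfer}
Assume~\eqref{eq:ell} and~\eqref{eq:E}. Suppose that $\e^{-\beta}\int h:(F(\frac\cdot\e)-\E[F])$ converges in law for every bounded local matrix field $F$ and every $h\in C_c^\infty(\R^d)^{d\times d}$. Then $\e^{-\beta}(X_\e-\E[X_\e])$ converges in law, with all moments. If the former limits are Gaussian, so is the latter.
\end{cor}

A bound on variances alone gives almost the same rates. The next theorem applies, for instance, if the maximal correlation between $\F_r$ and its translate by $x$ is $O((r/|x|)^{2\beta})$ with $2\beta<d$. No condition on three or more regions is needed.

\begin{theor}\label{th:L2}
Assume~\eqref{eq:ell}, and assume~\eqref{eq:E} only for $p=q=2$ and $\alpha=\beta$. Replace $\beta$ by any smaller positive exponent in Theorem~\ref{th:main}. Then~(i) holds with $p=2$, (ii) holds, and~(iii) holds with $p=1$ and $\Xi^\gamma\in\Ld^1(\Omega)$.
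\end{theor}

Finally, let $(\sigma_x)_{x\in\Z^2}$ be the critical Ising model. Set $\sigma(x):=\sigma_{\lfloor x+\vartheta\rfloor}$, with $\vartheta$ independent and uniform in $[0,1)^2$. Camia, Garban and Newman~\cite{CGN} proved that $\e^{-1/8}\sigma(\frac\cdot\e)$ converges in law to a non-Gaussian, conformally covariant random distribution~$\Phi$, the magnetization field.

\begin{theor}\label{th:ising}
Let $d=2$ and $\Aa=(1+t\sigma)\Id$ with $-1<t<1$. Then~\eqref{eq:E} holds with $\alpha=\beta=\frac18$. There is $c(t)\in\R$ such that, for all $f,g\in H^\infty(\R^2)^2$,
\[\Big\|\int_{\R^2}g\cdot(\nabla u_\e-\nabla\bar u)-c(t)\int_{\R^2}\sigma(\tfrac\cdot\e)\,\nabla\bar v\cdot\nabla\bar u\Big\|_2=o(\e^{1/8}).\]
Consequently, $\e^{-1/8}\int g\cdot(\nabla u_\e-\nabla\bar u)$ converges in law to $c(t)\,\Phi(\nabla\bar v\cdot\nabla\bar u)$. The function $c$ is analytic with $c'(0)=1$, so that its zeros in $(-1,1)$ are isolated.
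\end{theor}

We mention the limitations of these results. They give algebraic moments only, and no rate of convergence in law. At integer orders we lose a full logarithm, where~\cite{DO} loses at most its square root. Since~\eqref{eq:E} concerns all measurable local functions, it excludes some smooth Gaussian fields covered by~\cite{DO}, such as those with analytic realizations. Lastly, we do not exclude zeros of $c$ other than $t=0$.

\subsection*{Outline of the article}
Section~\ref{sec:cg} introduces the coarse-grained operators, the renormalization identity, and the locality estimates. Section~\ref{sec:fluct} makes~\eqref{eq:idea} rigorous and deduces the optimal fluctuation bound. Theorems~\ref{th:main} and~\ref{th:L2} and the two corollaries are proved in Section~\ref{sec:proof}. Section~\ref{sec:crit} treats critical Markov fields and proves Theorem~\ref{th:ising}.

\subsection*{Notation}
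\begin{enumerate}[$\bullet$]
\item The norm of $\Ld^2(\R^d)$ is $\|\cdot\|$, and $\jb{g,f}=\int\bar g\cdot f$. We set $\jb z=(1+|z|^2)^{1/2}$. The spectrum of a function is the support of its Fourier transform.
\item In Sections~\ref{sec:cg}--\ref{sec:proof}, the scales indexing coarse-grained operators belong to $\{1,2,4,\ldots\}\cup\{\infty\}$, and sums over $r$ are dyadic.
\item The letters $N$ and $\eta$ denote an arbitrarily large and an arbitrarily small positive exponent. They may change from line to line. Constants in $\lesssim$ may depend on them and on $p$, but never on scales or on the realization.
\end{enumerate}

\section{Coarse-grained operators}\label{sec:cg}

Let $\Bb:=\Id-\Aa$. Let $\Gamma$ be the orthogonal projection onto gradients, with symbol $\Gamma(\xi)=\xi\otimes\xi/|\xi|^2$ and $\Gamma(0):=0$. For $\e=1$, equation~\eqref{eq:pde} reads
\begin{equation}\label{eq:LS}
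\nabla u=-(1-\Gamma\Bb)^{-1}\Gamma f.
\end{equation}
In this section and the next, $\Bb$ may be complex, with operator norm at most $\kappa$.

\begin{defin}[Coarse-graining]
For $1\le r\le\infty$, with $\Pi_\infty:=0$, set
\[\Gamma_r:=\Gamma(1-\Pi_r),\qquad E_r:=(1-\Gamma_r\Bb)^{-1},\qquad T_r:=\Bb E_r,\]
and split $T_r=M_r+W_r$ with $M_r:=\E[T_r]$. For $r<s\le\infty$, set
\[K_{r,s}:=\Gamma_s-\Gamma_r,\qquad\Theta_{r,s}:=K_{r,s}+K_{r,s}T_sK_{r,s},\qquad Q_{r,s}:=W_r\Theta_{r,s}W_r.\]
\end{defin}

As $\|\Gamma_r\|\le1$, all these operators are bounded on $\Ld^2(\R^d)^d$ in terms of $\kappa$. By stationarity, $M_r$ is a matrix Fourier multiplier. The symbol of $K_{r,s}$ is supported in $\{\frac1s\le|\xi|\le\frac2r\}$. Hence, with $P_r:=\Pi_{r/2}$,
\begin{equation}\label{eq:supp}
K_{r,s}=K_{r,s}P_r,\qquad\Theta_{r,s}=P_r\Theta_{r,s}P_r.
\end{equation}
The next lemma writes $T_s$ as the sum of a deterministic term, a term linear in $W_r$, and a quadratic remainder.

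\begin{lem}[Renormalization identity]\label{lem:id}
For $r<s\le\infty$, the deterministic multipliers $S:=(1-K_{r,s}M_r)^{-1}$ and $S':=(1-M_rK_{r,s})^{-1}$ exist and are bounded in terms of $\kappa$, and
\begin{equation}\label{eq:id}
T_s=M_rS+S'(W_r+Q_{r,s})S.
\end{equation}
Set $Y_1:=T_1+Q_{1,2}$, and $Y_r:=Q_{r,2r}$ for $r\ge2$. If $R\ge2$ and $f,g$ have spectrum in $\overline{B_{1/R}}$, then
\begin{equation}\label{eq:tel}
\jb{g,T_Rf}=\sum_{r<R}\jb{g,Y_rf}.
\end{equation}
\end{lem}

We describe the low-frequency part of these operators by stationary fields. Let $\zeta$ be the convolution kernel of $P_1$, and $\zeta_{r,x}:=r^{-d/2}\zeta(\frac{\cdot-x}r)$. For $A\in\{T_r,W_r,Y_r,Q_{r,2r},Q_{r,4r}\}$ and $z\in\R^d$, define the stationary matrix field $A[z]$ by
\[e'\cdot A[z](x)e:=\jb{\zeta_{r,x}e',A\zeta_{r,x+rz}e},\qquad e,e'\in\R^d.\]
Writing out the two convolutions gives
\begin{equation}\label{eq:kernel}
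(P_rAP_rf)(x)=\int_{\R^d}A[z](x)f(x+rz)\,dz.
\end{equation}

\begin{defin}[Range]
An operator $A$ has \emph{range $r$} if $\xi\mapsto e^{-i\xi\cdot x}Ae^{i\xi\cdot x}$ is smooth in operator norm, with derivatives of order $k$ bounded by $C_kr^k$ for all $k\ge0$. A random variable $F$ has \emph{range $r$} if almost surely $|F|\lesssim1$ and $|F-\E[F|\F_{Lr}]|\lesssim L^{-N}$ for all $L\ge1$.
\end{defin}

\begin{lem}[Locality]\label{lem:loc}
For $r<s<\infty$, the multipliers $S,S'$ have range $s$. For $A$ as above, $|A[z]|\lesssim\jb z^{-N}$, and $A[z]$ has range $r$ uniformly in $z$. For $s\in\{2r,4r\}$ and $p\ge1$,
\begin{equation}\label{eq:Qker}
\|Q_{r,s}[z]\|_p\lesssim\jb z^{-N}\int_{\R^d}\jb y^{2N}\|W_r[y]\|_{2p}^2\,dy.
\end{equation}
\end{lem}

The hypothesis~\eqref{eq:E} enters only through the second part of the following lemma.

\begin{lem}[Averaging]\label{lem:av}$ $
\begin{enumerate}[(i)]
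\item Let $f,g$ be deterministic with spectrum in $\overline{B_{1/\rho}}$, where $\rho\ge r/2$. For $A$ as above and $p\ge1$,
\begin{align}
N_p(\jb{g,Af})&\lesssim\int_{\R^d}\big\||g|\,|f(\cdot+ry)|\big\|_{\Ld^1(\R^d)}\,N_p\big(\Pi_{\rho/2}A[y]\big)\,dy,\label{eq:lin}\\
\big\|\,\|P_rW_rf\|^2\big\|_p&\lesssim\|f\|^2\int_{\R^d}\jb y^{d+1}\big\|\Pi_{\rho/2}|W_r[y]|^2\big\|_p\,dy.\label{eq:quad}
\end{align}
The bound~\eqref{eq:quad} also holds with $W_r^*$ on the left-hand side.
\item Suppose that~\eqref{eq:E} holds for the pair $(p,q)$, and that $F$ has range $r$. For all $R>0$ and $k\ge0$,
\begin{align}
N_p(\Pi_RF)&\lesssim(1\wedge r^\alpha R^{-\beta})\|F\|_q^{1-\eta},\label{eq:av}\\
N_p\big(\Pi_R(F-\E[F|\F_{2^kr}])\big)&\lesssim2^{-k}r^\alpha R^{-\beta}\|F\|_q^{1-\eta}.\label{eq:av2}
\end{align}
\end{enumerate}
\end{lem}

\subsection{Proof of Lemma~\ref{lem:id}}
We drop the indices of $M_r,W_r,K_{r,s},\Theta_{r,s}$.

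\step1 Existence of $S$ and $S'$.\\
For deterministic $f$, we have $E_rf=(f+\Gamma_rMf)+\Gamma_rWf$ and $\Bb E_rf=Mf+Wf$. In both sums, the second term is centered and the first is deterministic. Therefore
\[\|Mf\|^2+\E\|Wf\|^2\le\kappa^2\big(\|f+\Gamma_rMf\|^2+\E\|Wf\|^2\big),\]
and so $\|Mf\|\le\kappa\|f+\Gamma_rMf\|$. Let $h:=(1-KM)f$. Then $f+\Gamma_rMf=h+\Gamma_sMf$, which gives $\|Mf\|\le\frac\kappa{1-\kappa}\|h\|$ and $\|f\|\le\frac1{1-\kappa}\|h\|$. The symbol of $1-KM$ is a square matrix, so this lower bound makes it invertible, with $\|S\|\le\frac1{1-\kappa}$. Then $S'=1+MSK$ and $S'M=MS$.

\step2 The identities.\\
The resolvent formula yields
\begin{equation}\label{eq:res}
E_s-E_r=E_sKT_r,\qquad T_s-T_r=T_sKT_r=T_rKT_s.
\end{equation}
With $T_r=M+W$, the last two relations become
\[T_s(1-KM)=M+(1+T_sK)W,\qquad(1-MK)T_s=M+W(1+KT_s).\]
The first of these implies $(1+KT_s)(1-KM)=1+\Theta W$. Multiplying the second on the right by $1-KM$, we get
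\[(1-MK)T_s(1-KM)=M(1-KM)+W+W\Theta W,\]
which is~\eqref{eq:id}. Now let $s=2r\le R$. Then $K$ vanishes on the spectra of $f$ and $g$, so that $Sf=f$ and $(S')^*g=g$. Thus $\jb{g,(T_{2r}-T_r)f}=\jb{g,Q_{r,2r}f}$, and summing over $r$ gives~\eqref{eq:tel}.\qed

\subsection{Proof of Lemma~\ref{lem:loc}}
By the Leibniz rule, having range $r$ is preserved by sums, products, adjoints, expectations, and bounded inverses. Both $\Bb$ and $\Gamma_r$ have range $r$. Hence $E_r,T_r,M_r,W_r$ have range $r$, and $S,S',\Theta_{r,s}$ have range $s$.

If $A$ has range $r$, its $k$-fold commutators with the coordinates are $O(r^k)$. It follows that $A$ is bounded on $\Ld^2$ with weight $\jb{\frac xr-z}^{2N}$, uniformly in $z$. Since $\jb z\lesssim\jb{\frac xr}\jb{\frac xr-z}$, we obtain
\begin{equation}\label{eq:off}
|\jb{g,Af}|\lesssim\jb z^{-N}\,\|\jb{\tfrac xr}^Ng\|\,\|\jb{\tfrac xr-z}^Nf\|.
\end{equation}
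This proves the decay of $A[z]$. Next, recall~\eqref{eq:supp} and apply~\eqref{eq:off} to $\Theta_{r,s}$, with $g=P_rW_r^*\zeta_{r,0}e'$ and $f=P_rW_r\zeta_{r,rz}e$. For unit vectors $e,e'$,
\[|g(ry)|\le r^{-d/2}|W_r[y](0)|,\qquad|f(rz-ry)|\le r^{-d/2}|W_r[y](rz-ry)|.\]
Minkowski's inequality and stationarity then give~\eqref{eq:Qker}.

It remains to bound the range of $A[z]$. Define $A'$ like $A$, with $\Bb$ replaced by $\Bb':=\Bb\mathbf 1_{B_{Lr}}$ in $T_r,T_{2r},T_{4r}$, and with $M_r$ unchanged. Then $A'$ is $\F_{Lr}$-measurable. We have
\[T_r-T_r'=(1-\Bb\Gamma_r)^{-1}(\Bb-\Bb')(1-\Gamma_r\Bb')^{-1}.\]
So $A-A'$ is a sum of at most four terms $A_1(\Bb-\Bb')A_2$, with $A_1,A_2$ of range $r$. Each contributes at most $C\|\mathbf 1_{\R^d\setminus B_{Lr}}A_1^*\zeta_{r,0}e'\|\lesssim L^{-N}$ to $e'\cdot A[z](0)e$. Thus $A[z]$ is within $O(L^{-N})$ of an $\F_{Lr}$-measurable variable, and hence of its conditional expectation.\qed

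\subsection{Proof of Lemma~\ref{lem:av}}
Let $h\in\Ld^1(\R^d)$ have spectrum in $\overline{B_{2/\rho}}$, and let $F$ be stationary. Then $\int hF=\int h\,\Pi_{\rho/2}F$, whence
\begin{equation}\label{eq:band}
\Big\|\int_{\R^d}hF\Big\|_p\le\|h\|_{\Ld^1(\R^d)}\|\Pi_{\rho/2}F\|_p.
\end{equation}
In~(i) we have $P_rf=f$ and $P_rg=g$, so~\eqref{eq:kernel} applies. Taking $h=\bar g\otimes f(\cdot+ry)$ in~\eqref{eq:band} gives~\eqref{eq:lin}. By the Cauchy--Schwarz inequality,
\[\|P_rW_rf\|^2\lesssim\int_{\R^d}\jb y^{d+1}\int_{\R^d}|W_r[y](x)|^2|f(x+ry)|^2\,dx\,dy.\]
Taking $h=|f(\cdot+ry)|^2$ gives~\eqref{eq:quad}. The same argument applies to the adjoint, because $(W_r^*)[y]$ is a translate of $(W_r[-y])^*$.

For~(ii), note that~\eqref{eq:E} extends trivially to $R<r$, since $\alpha\ge\beta$ and $\Pi_R$ is bounded on $\Ld^p(\Omega)$. Write $F=\sum_{j\ge0}G_j$, with $G_0:=\E[F|\F_r]$ and $G_j:=\E[F|\F_{2^jr}]-\E[F|\F_{2^{j-1}r}]$. Then
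\[\|G_j\|_q\lesssim\|F\|_q\wedge2^{-jN}\le2^{-jN\eta}\|F\|_q^{1-\eta}.\]
Choose $N\eta\ge\alpha+1$. By~\eqref{eq:E}, $N_p(\Pi_RG_j)\lesssim2^{-j}r^\alpha R^{-\beta}\|F\|_q^{1-\eta}$. Both claims follow by summation, together with the trivial bound $N_p(\Pi_RF)\lesssim\|F\|_q$.\qed

\section{Optimal fluctuation bounds}\label{sec:fluct}

This section contains the core of the argument.

\begin{prop}\label{prop:W}
Under~\eqref{eq:E}, for all $p<\infty$, $z\in\R^d$, $\rho>0$ and dyadic $r$,
\begin{gather}
\|W_r[z]\|_p\lesssim r^{-\beta}\jb z^{-N},\qquad\|Y_r[z]\|_p\lesssim r^{-2\beta}\jb z^{-N},\label{eq:W}\\
N_p(\Pi_\rho Y_r[z])\lesssim\rho^{-\beta}r^{\alpha-2\beta+\eta}\jb z^{-N}.\label{eq:Yav}
\end{gather}
Under the hypothesis of Theorem~\ref{th:L2}, the two bounds in~\eqref{eq:W} hold for $p=2$ and $p=1$ respectively, with $\beta$ replaced by any smaller exponent.
\end{prop}

\begin{proof}
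Let $\omega_p(r):=\sup_z\|W_r[z]\|_p$. By Lemma~\ref{lem:loc}, $\omega_p(r)\lesssim1$ and
\begin{equation}\label{eq:interp}
\|W_r[z]\|_p\lesssim\omega_p(r)^{1-\eta}\jb z^{-N}.
\end{equation}

\step1 If~\eqref{eq:E} holds for the pair $(p,q)$, then for $R\ge2r$,
\begin{equation}\label{eq:rec}
\omega_p(R)\lesssim\omega_2(r)^{2-\eta}+r^\alpha R^{-\beta}\omega_q(r)^{1-\eta}.
\end{equation}
Apply~\eqref{eq:id} with $s=R$. For unit vectors $e,e'$, set
\begin{equation}\label{eq:fg}
f:=S\zeta_{R,Rz}e,\qquad g:=(S')^*\zeta_{R,0}e'.
\end{equation}
These functions are deterministic and bounded in $\Ld^2$, with spectrum in $B_{4/R}$. Moreover,
\begin{equation}\label{eq:split}
\|e'\cdot W_R[z]e\|_p\le N_p(\jb{g,W_rf})+N_p(\jb{g,Q_{r,R}f}).
\end{equation}
By~\eqref{eq:lin}, \eqref{eq:av} and~\eqref{eq:interp}, the first term is $\lesssim r^\alpha R^{-\beta}\omega_q(r)^{1-\eta}$. For the second, \eqref{eq:supp} gives
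\[|\jb{g,Q_{r,R}f}|\lesssim\|P_rW_r^*g\|^2+\|P_rW_rf\|^2.\]
The variable $|W_r[y]|^2$ has range $r$ and is $\lesssim|W_r[y]|$. Separating its mean and using~\eqref{eq:av},
\[\big\|\Pi_{R/8}|W_r[y]|^2\big\|_p\lesssim\|W_r[y]\|_2^2+r^\alpha R^{-\beta}\|W_r[y]\|_q^{1-\eta}.\]
With~\eqref{eq:quad} and~\eqref{eq:interp}, this proves~\eqref{eq:rec}.

\step2 There is $\theta_1>0$ such that $\omega_2(R)\lesssim R^{-\theta_1}$.\\
The recursion~\eqref{eq:rec} needs some initial smallness. We obtain it at small contrast and then continue analytically. Replace $\Bb$ by $t\Bb$ with $t\in\mathbb C$, and write $\omega_2^t$ for the corresponding quantity. For $|t|\le1$, the bound~\eqref{eq:rec} holds with constants independent of $t$, and $\omega_2^t\lesssim|t|$.

Since $\alpha<2\beta$, we may fix $\frac12<\nu<\frac\beta\alpha$, and then $\eta$ with $\nu(2-\eta)>1$. Let $2\theta_0:=\beta-\nu\alpha>0$. Given a large $R$, choose the dyadic $r\in(\frac12R^\nu,R^\nu]$. If $\omega_2^t(r)\le r^{-\theta_0}$, then~\eqref{eq:rec} gives
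\[\omega_2^t(R)\le CR^{-\nu(2-\eta)\theta_0}+CR^{-2\theta_0}\le R^{-\theta_0},\]
provided that $R\ge R_0$, where $R_0$ does not depend on $t$. Choose $0<t_0<1$ so small that $\omega_2^t\le R_0^{-\theta_0}$ for $|t|\le t_0$. By induction, $\omega_2^t(R)\le R^{-\theta_0}$ for all $R$ and all $|t|\le t_0$.

The map $t\mapsto W_R[z]\in\Ld^2(\Omega)$ is holomorphic on $|t|<\kappa^{-1}$. It is bounded on $|t|\le\kappa^{-1/2}$, uniformly in $R$ and $z$. The three-circles theorem gives the claim at $t=1$.

\step3 Conclusion under the hypothesis of Theorem~\ref{th:L2}.\\
Here $p=q=2$ and $\alpha=\beta$. Suppose that $\omega_2(r)\lesssim r^{-\theta}$, and choose $r\simeq R^{\beta/(\beta+\theta)}$ in~\eqref{eq:rec}. We get the same bound with the exponent $(2-\eta)\beta\theta/(\beta+\theta)$. Starting from $\theta_1$, the iterates of this map converge to $(1-\eta)\beta$. We conclude by~\eqref{eq:interp} and~\eqref{eq:Qker}.

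\step4 Conclusion under~\eqref{eq:E}.\\
Call $\theta$ \emph{admissible} if $\|W_r[z]\|_p\lesssim r^{-\theta}\jb z^{-N}$ for all finite $p$ and $N$. Step~2 and~\eqref{eq:rec} with $r\simeq R^\nu$ give $\omega_p(R)\lesssim R^{-\nu\theta_1}+R^{-2\theta_0}$ for every $p$. By~\eqref{eq:interp}, some $\theta>0$ is admissible.

Let $\theta$ be admissible. By~\eqref{eq:Qker} and~\eqref{eq:av}, for $A\in\{Y_r,Q_{r,4r}\}$ and $\rho>0$,
\begin{equation}\label{eq:Ytheta}
\|A[y]\|_p\lesssim r^{-2\theta}\jb y^{-N},\qquad N_p(\Pi_\rho A[y])\lesssim(1\wedge r^\alpha\rho^{-\beta})\,r^{-2\theta+\eta}\jb y^{-N}.
\end{equation}
Let $R\ge8$, and use~\eqref{eq:fg}--\eqref{eq:split} between the scales $R/4$ and $R$. The spectra of $f,g$ lie in $B_{4/R}$, so~\eqref{eq:tel} applies to $T_{R/4}$. Hence
\[\|e'\cdot W_R[z]e\|_p\le\sum_{r<R/4}N_p(\jb{g,Y_rf})+N_p(\jb{g,Q_{R/4,R}f}).\]
As $S,S'$ have range $R$, both $\|\jb{\frac xR}^Ng\|$ and $\|\jb{\frac xR-z}^Nf\|$ are bounded. For $r\le R$, this gives $\||g|\,|f(\cdot+ry)|\|_{\Ld^1}\lesssim\jb z^{-N}\jb y^N$. By~\eqref{eq:lin} and~\eqref{eq:Ytheta},
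\[\|W_R[z]\|_p\lesssim\jb z^{-N}\sum_r(1\wedge r^\alpha R^{-\beta})\,r^{-2\theta+\eta}.\]
If $2\theta\le\alpha$, the sum is $\lesssim R^{-(2\theta-\eta)\beta/\alpha}$, so every exponent below $\frac{2\beta}\alpha\theta$ is admissible. Since $\frac{2\beta}\alpha>1$, finitely many iterations lead to an admissible $\theta>\frac\alpha2$. For such $\theta$ the sum is $\lesssim R^{-\beta}$, and therefore $\beta$ itself is admissible. The bounds on $Y_r$ are~\eqref{eq:Ytheta} with $\theta=\beta$.
\end{proof}

\section{Proof of the higher-order expansions}\label{sec:proof}

In view of~\eqref{eq:W}, for $|\gamma|<2\beta$ the series
\[B^\gamma:=\sum_r\int_{\R^d}\frac{(rz)^\gamma}{\gamma!}\,Y_r[z]\,dz\]
converges in $\Ld^p(\Omega)$. We define
\[\bar\Aa^\gamma:=\mathbf 1_{\gamma=0}\Id-\E[B^\gamma],\qquad\Xi^\gamma:=\E[B^\gamma]-B^\gamma.\]
Taylor remainders will be summed by means of the elementary bound
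\begin{equation}\label{eq:sum}
\sum_{r<R}r^{-s}(r/R)^{\lceil s\rceil}+\sum_{r\ge R}r^{-s}(r/R)^{\lceil s\rceil-1}\lesssim\mu_s(\tfrac1R),\qquad s>0,\quad R\ge2.
\end{equation}

\subsection{Proof of Theorems~\ref{th:main} and~\ref{th:L2}}
In Steps~1--4 we take $\e=1$. We assume there that $\|f\|=\|g\|=1$ and that $f,g$ have spectrum in $\overline{B_{1/R}}$, with $R\ge2$ dyadic. We prove the estimates with $\frac1R$ in place of $\e$ on the right-hand sides. Let $n:=\lceil2\beta\rceil$.

\step1 Reduction to scale $R$, and proof of~(i).\\
Use Lemma~\ref{lem:id} between the scales $R$ and $\infty$, so that $K:=K_{R,\infty}$ equals $\Gamma$ on $\overline{B_{1/R}}$. Set
\[U:=-S\Gamma f,\qquad V:=-(S')^*\Gamma g.\]
These fields are deterministic and bounded in $\Ld^2$, with spectrum in $\overline{B_{1/R}}$. By~\eqref{eq:LS}, $\nabla u=-(\Gamma+\Gamma T_\infty\Gamma)f$. We insert~\eqref{eq:id} and use that $1+\Gamma M_RS=S$ on $\overline{B_{1/R}}$. This gives
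\begin{equation}\label{eq:X}
X_1=\jb{g,U}-\jb{V,W_RU}-\jb{V,Q_{R,\infty}U}.
\end{equation}
By~\eqref{eq:res}, we also have $E_\infty(1-KM_R)=E_R+E_\infty KW_R$. Applied to $U$, this reads
\begin{equation}\label{eq:nablau}
\nabla u=E_RU+E_\infty KW_RU.
\end{equation}
By~\eqref{eq:quad} and~\eqref{eq:W}, the norms $\|P_RW_RU\|$ and $\|P_RW_R^*V\|$ are $O(R^{-\beta})$ in $\Ld^p(\Omega)$. The last two terms of~\eqref{eq:X} are both $\lesssim\|P_RW_RU\|$, which proves~(i). In addition,
\begin{equation}\label{eq:rem}
\|\jb{V,Q_{R,\infty}U}\|_p\lesssim R^{-2\beta},\qquad\|\nabla u-E_RU\|_{\Ld^2(\R^d\times\Omega)}\lesssim R^{-\beta}.
\end{equation}

\step2 Taylor expansion of $T_R$ and $E_R$.\\
In this step $U,V$ may be any deterministic fields that are bounded in $\Ld^2$ and have spectrum in $\overline{B_{1/R}}$. By~\eqref{eq:tel} and~\eqref{eq:kernel},
\begin{equation}\label{eq:TR}
\jb{V,T_RU}=\sum_{r<R}\int_{\R^d}\big\langle V,Y_r[z]\,U(\cdot+rz)\big\rangle\,dz.
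\end{equation}
The translate $U(\cdot+rz)$ differs from $\sum_{|\gamma|<n}\frac{(rz)^\gamma}{\gamma!}\partial^\gamma U$ by $O((r|z|/R)^n)$ in $\Ld^2$. Also, $\|\partial^\gamma U\|\lesssim R^{-|\gamma|}$. We complete the sum over $r$ and use~\eqref{eq:W} and~\eqref{eq:sum} to obtain
\begin{equation}\label{eq:TaylorT}
\Big\|\jb{V,T_RU}-\sum_{|\gamma|<2\beta}\jb{V,B^\gamma\partial^\gamma U}\Big\|_p\lesssim\mu_{2\beta}(\tfrac1R).
\end{equation}
Since $U,V$ are arbitrary, taking expectations yields
\begin{equation}\label{eq:TaylorM}
\sup_{|\xi|\le1/R}\Big|\Id-M_R(\xi)-\sum_{|\gamma|<2\beta}\bar\Aa^\gamma(i\xi)^\gamma\Big|\lesssim\mu_{2\beta}(\tfrac1R).
\end{equation}

For $E_R$, we use~\eqref{eq:res} and $K_{r,2r}M_rU=0$ to write
\[E_RU=E_1U+\sum_{r<R}E_{2r}K_{r,2r}P_rW_rP_rU.\]
Let $D$ be the self-adjoint generator of translations on $\Ld^2(\Omega)$. A multiplier $m(-i\nabla)$ maps $e^{i\xi\cdot x}F(x)$ to $e^{i\xi\cdot x}(m(\xi+D)F)(x)$. Thus $E_r$ acts at frequency $\xi$ as $E_r(\xi):=(1-\Gamma_r(\xi+D)\Bb)^{-1}$. The derivatives of order $k$ of $E_r(\xi)$ are $O(r^k)$ as operators on $\Ld^2(\Omega)$. By~\eqref{eq:kernel},
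\[E_RU(x)=\sum_{r<R}\int_{\R^d}e^{i\xi\cdot x}\,\Psi_r(\xi)(x)\,\hat U(\xi)\,\frac{d\xi}{(2\pi)^d},\]
with the stationary symbols
\[\Psi_r(\xi):=\mathbf 1_{r=1}E_1(\xi)\Id+E_{2r}(\xi)K_{r,2r}(\xi+D)\int_{\R^d}e^{ir\xi\cdot z}W_r[z]\,dz.\]
By~\eqref{eq:W}, $\|\partial_\xi^\gamma\Psi_r(\xi)\|_2\lesssim r^{|\gamma|-\beta}$. For $|\gamma|<\beta$ we may therefore define
\[\psi^\gamma:=\frac{(-i)^{|\gamma|}}{\gamma!}\sum_r\partial_\xi^\gamma\Psi_r(0)\in\Ld^2(\Omega).\]
In computing norms in $\Ld^2(\R^d\times\Omega)$, stationarity allows us to evaluate the symbols at $x=0$, and then Plancherel's identity applies. Taylor's formula in $\xi$ and~\eqref{eq:sum} give
\begin{equation}\label{eq:TaylorE}
\Big\|E_RU-\sum_{|\gamma|<\beta}\psi^\gamma\partial^\gamma U\Big\|_{\Ld^2(\R^d\times\Omega)}\lesssim\mu_\beta(\tfrac1R).
\end{equation}
At $\xi=0$ the sum telescopes to $E_R(0)\Id$, and $\Gamma_R(D)\to\Gamma(D)$ strongly. Hence $\psi^0=(1-\Gamma(D)\Bb)^{-1}\Id$, which is $\Id+\nabla\varphi$ by the corrector equation. Consequently, $\bar\Aa^0=\Id-\lim_RM_R(0)=\Id-\E[\Bb\psi^0]=\bar\Aa$.

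\step3 Proof of~(ii) and~(iii).\\
With $e=\xi/|\xi|$, set
\[m_R(\xi):=e\cdot(\Id-M_R(\xi))e,\qquad m(\xi):=\sum_{|\gamma|<2\beta}(i\xi)^\gamma\,e\cdot\bar\Aa^\gamma e.\]
Then $\hat U=-m_R^{-1}\Gamma\hat f$, and $|m_R|\gtrsim1$ on $\overline{B_{1/R}}$ because $S$ is bounded. By~\eqref{eq:hom}, the Fourier transform of $\nabla\bar u_1$ is $-\ell\,\Gamma\hat f$, where $\ell$ is the Taylor polynomial of degree $n-1$ of $1/m$ in the variable $|\xi|$. Since $e\cdot\bar\Aa e\ge1-\kappa$, the function $\ell$ is bounded on $B_1$ and $m\ell=1+O(|\xi|^n)$. Now~\eqref{eq:TaylorM} gives $|m_R\ell-1|\lesssim\mu_{2\beta}(\frac1R)$ on $\overline{B_{1/R}}$. The same argument applies to $V$, as $(S')^*=(1-KM_R^*)^{-1}$. Therefore
\begin{equation}\label{eq:UV}
\|U-\nabla\bar u_1\|+\|V-\nabla\bar v_1\|\lesssim\mu_{2\beta}(\tfrac1R).
\end{equation}
The spectra being bounded, the same holds for derivatives. Item~(ii) follows from~\eqref{eq:rem}, \eqref{eq:TaylorE} and~\eqref{eq:UV}. Item~(iii) follows from~\eqref{eq:X}, \eqref{eq:rem}, \eqref{eq:UV} and the centered version of~\eqref{eq:TaylorT}.

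\step4 Proof of~(iv).\\
Note that $\delta<\beta$. Center~\eqref{eq:TR}, and replace the weight $V\otimes U(\cdot+rz)$ by $\nabla\bar v\otimes\nabla\bar u$. The difference of the two weights has spectrum in $\overline{B_{2/R}}$. By~\eqref{eq:UV}, its $\Ld^1$ norm is $\lesssim\jb z(r/R)^\delta$. By~\eqref{eq:band} and~\eqref{eq:Yav}, the resulting error in $\Ld^p(\Omega)$ is
\[\lesssim R^{-\beta}\sum_{r<R}r^{\alpha-2\beta+\eta}(r/R)^\delta\lesssim R^{-\beta-\delta}.\]
The terms with $r\ge R$ in the series for $\Xi^0$ contribute $O(R^{-2\beta})$. With~\eqref{eq:X} and~\eqref{eq:rem}, this proves the first claim. For the second, take
\[F_k:=-\sum_{r\le2^k}\int_{\R^d}\E\big[Y_r[z]\,\big|\,\F_{2^kr}\big]\,dz.\]
This field is bounded and local. By~\eqref{eq:av2}, \eqref{eq:W} and~\eqref{eq:Yav},
\[\sup_{\rho>0}\rho^\beta N_p\big(\Pi_\rho(\Xi^0-F_k)\big)\lesssim\sum_r\big(2^{-k}+\mathbf 1_{r>2^k}\big)r^{\alpha-2\beta+\eta},\]
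which tends to $0$.

\step5 General data.\\
Decompose $f=\sum_{j\ge0}f_j$ and $g=\sum_{k\ge0}g_k$ dyadically in frequency, with spectra in $B_{2^j}$ and $B_{2^k}$. Each quantity to be estimated is linear in $f$, and linear in $g$ when $g$ appears. Fix $j,k$ and set $L:=2^{j\vee k}$.

If $L\e\le\frac12$, the unitary dilation $f\mapsto\e^{d/2}f(\e\cdot)$ brings us to the previous steps with $R\simeq(L\e)^{-1}$. If $L\e>\frac12$, we bound each term separately. The energy estimate and the moment bounds on $\Xi^\gamma,\psi^\gamma$ give $C(L\e)^{3n}\|f_j\|\|g_k\|$. In both cases we obtain the claimed right-hand side times $L^{3n}\|f_j\|\|g_k\|$. This is summable for $f,g\in H^{3n+1}$, and Theorem~\ref{th:main} follows.

Finally, the proofs of~(i) for $p=2$, of~(ii), and of~(iii) for $p=1$ use only the $\Ld^2$ bound on $W_r[z]$ and the $\Ld^1$ bound on $Y_r[z]$. Theorem~\ref{th:L2} therefore follows from the last part of Proposition~\ref{prop:W}.\qed

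\begin{rem}[Link with the standard commutator]\label{rem:Xi}
We have $\|\Pi_{2R}(\Xi-\Xi^0)\|_1\lesssim R^{-\beta-\delta}$. To see this, let the operators act on stationary fields, that is, at frequency $\xi=0$. Then~\eqref{eq:res} gives
\[\nabla\varphi=\Gamma_RW_R\Id+E_\infty K_{R,\infty}W_R\Id,\qquad T_\infty\Id=T_R(\Id+\Pi_R\nabla\varphi).\]
The first identity shows that $\|\Pi_R\nabla\varphi\|_2\lesssim\|P_RW_R\Id\|_2\lesssim R^{-\beta}$. With $\bar\Bb:=\Id-\bar\Aa$, the second shows that
\[-\Pi_{2R}\Xi=\Pi_{2R}W_R\Id+\Pi_{2R}(M_R-\bar\Bb)(\Id+\Pi_R\nabla\varphi)+\Pi_{2R}W_R\Pi_R\nabla\varphi.\]
By~\eqref{eq:tel} and~\eqref{eq:W}, the first term is $-\Pi_{2R}\Xi^0+O(R^{-2\beta})$. The second is $O(R^{-\beta-\delta})$ by~\eqref{eq:TaylorM}. The third is $O(R^{-2\beta})$ in $\Ld^1(\Omega)$ by~\eqref{eq:kernel} and~\eqref{eq:W}.
\end{rem}

\subsection{Proof of Corollary~\ref{cor:iff}}
Assume~(a). Interpolation with the boundedness of $\Pi_R$ on $\Ld^p(\Omega)$ gives $N_p(\Pi_RF)\lesssim(r/R)^{\beta(1-p/q)}\|F\|_q$. Let $\Aa$ be $\G_r$-measurable. The restriction of $\Aa(r\cdot)$ to $B_\rho$ is $\G_{2r\rho}$-measurable for $\rho\ge1$. So $\Aa(r\cdot)$ satisfies~\eqref{eq:E} with any $\alpha=\beta<\beta_0$, and with constants independent of $r$ and $\Aa$. Theorem~\ref{th:main}(i) gives~(b) for $r\e\le\frac12$, and the energy estimate covers the other case.

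Assume~(b), and let $F$ be real and $\G_r$-measurable with $|F|\le1$. Take $\Aa=(1+tF)\Id$ and $f=g=\nabla w$, with $w$ a real Schwartz function and $\|\nabla w\|=1$. By~\eqref{eq:LS}, $X_\e(t)$ is holomorphic on $|t|<1$ and bounded by $(1-|t|)^{-1}$. Moreover,
\[X_\e'(0)=\int_{\R^d}hF(\tfrac\cdot\e),\qquad h:=|\nabla w|^2.\]
Polynomial interpolation at the points $0,s,\ldots,ks\le\frac12$ gives $X_\e'(0)=s^{-1}\sum_jc_jX_\e(js)+O(s^k)$, where the $c_j$ depend only on $k$. Thus $N_p(X_\e'(0))\lesssim s^{-1}(r\e)^\beta+s^k$. Optimizing in $s$ gives the bound $(r\e)^{\beta k/(k+1)}$.

As $\hat h(0)=1$, the function $\chi(L\cdot)/\hat h$ is smooth and compactly supported for some fixed large~$L$. Hence $\Pi_{L/\e}F$ is a superposition of translates of $X_\e'(0)$, with total weight bounded independently of $\e$. Since $k$ and $\beta<\beta_0$ are arbitrary, (a) follows.\qed

\subsection{Proof of Corollary~\ref{cor:transfer}}
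Let $m>\beta$ be an integer, and let $h=\sum_jh_j\in W^{m,1}(\R^d)$ be decomposed as in Step~5. By~\eqref{eq:band}, for any stationary $F$,
\begin{equation}\label{eq:test}
N_p\Big(\int_{\R^d}hF(\tfrac\cdot\e)\Big)\le\sum_j\|h_j\|_{\Ld^1}N_p(\Pi_{2^{-j}/\e}F)\lesssim\e^\beta\|h\|_{W^{m,1}}\sup_{R>0}R^\beta N_p(\Pi_RF).
\end{equation}
The weight $\nabla\bar v\otimes\nabla\bar u$ belongs to $W^{m,1}$, in which $C_c^\infty$ is dense. By Theorem~\ref{th:main}(iv), the variables $\e^{-\beta}(X_\e-\E[X_\e])$ are thus approximated by those of the hypothesis, with an $\Ld^2(\Omega)$ error whose upper limit as $\e\downarrow0$ is arbitrarily small. Their laws therefore converge, and the limit is a weak limit of the assumed limit laws. Weak limits of Gaussian laws are Gaussian. Moments converge by Theorem~\ref{th:main}(i).\qed

\section{Critical media}\label{sec:crit}

Let $\Lambda_r:=[-r,r]^d\cap\Z^d$. For Markov fields, the hypothesis~\eqref{eq:E} follows from a bound on the influence of boundary conditions. As before, a lattice field is extended by $Z(x):=Z_{\lfloor x+\vartheta\rfloor}$.

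\begin{lem}[Markov fields]\label{lem:markov}
Let $Z$ be a stationary nearest-neighbor Markov field on $\Z^d$, and let $0<\beta<\frac d2$. Assume that for all $2\le p<\infty$, all integers $1\le r\le\rho$, and all bounded functions $F$ of $Z|_{\Lambda_r}$,
\begin{equation}\label{eq:onept}
N_p\big(\E[F\,|\,Z|_{\Z^d\setminus\Lambda_\rho}]\big)\lesssim(r/\rho)^\beta\|F\|_p.
\end{equation}
Then $\Aa(x)=a_0(Z(x))$ satisfies~\eqref{eq:E} with $\alpha=\beta$ and $q=p$, for any measurable $a_0$.
\end{lem}

\begin{rem}[Free field]
The lattice Gaussian free field in dimension $d\ge3$ satisfies~\eqref{eq:onept} with $\beta=\frac d2-1$. Indeed, orthogonal projections onto the Gaussian spaces of $\Lambda_r$ and $\Z^d\setminus\Lambda_\rho$ are given by hitting distributions of simple random walk. The squared maximal correlation $\varrho^2$ of these spaces is thus the spectral radius of a nonnegative matrix. Its row sums are probabilities to return to $\Lambda_r$ after leaving $\Lambda_\rho$, so $\varrho^2\lesssim(r/\rho)^{d-2}$. If $\varrho\sqrt{p-1}\le1$, hypercontractivity~\cite{Nelson} bounds the left-hand side of~\eqref{eq:onept} by $\varrho\sqrt{p-1}\,\|F\|_2$. Otherwise~\eqref{eq:onept} is trivial.
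\end{rem}

For the Ising model we use the critical FK measure $\phi$ on $\Z^2$, together with the Edwards--Sokal coupling, the FKG inequality and the domain Markov property~\cite{Grimmett}. We write $\sigma_A:=\prod_{x\in A}\sigma_x$ and rely on the following known facts.
\begin{enumerate}[(F1)]
\item Crossing probabilities of rectangles with a fixed aspect ratio are bounded away from $0$ and $1$, uniformly in the size and the boundary conditions. Moreover, an event $\mathcal A$ depending on $\Lambda_n$ has probability $\simeq\phi(\mathcal A)$ in any domain containing $\Lambda_{2n}$, under any boundary conditions~\cite{DHN}.
\item We have $\phi(0\lra\partial\Lambda_n)\simeq n^{-1/8}$~\cite{DHN}. By quasi-multiplicativity~\cite[Theorem~1.3]{CDH} and~(F1), the annulus $\Lambda_\rho\setminus\Lambda_r$ is crossed with probability $\lesssim(r/\rho)^{1/8}$ under any boundary conditions.
\item We have $\E[\sigma_0\sigma_x]\sim C|x|^{-1/4}$ as $|x|\uparrow\infty$, with $C>0$~\cite{CHI}.
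\item For disjoint sets $A,B$ of even cardinality,
\[0\le\operatorname{Cov}[\sigma_A;\sigma_B]\le\sum\E[\sigma_{A'}\sigma_{B'}]\,\E[\sigma_{A\setminus A'}\sigma_{B\setminus B'}],\]
where the sum runs over $A'\subset A$ and $B'\subset B$ of odd cardinality~\cite[Section~4.3]{GJ}.
\end{enumerate}

\begin{lem}[Critical Ising model]\label{lem:ising}
The critical planar Ising model satisfies~\eqref{eq:onept} with $\beta=\frac18$. Moreover, for every bounded local function $F$ of $\sigma(\cdot)$, there is $c_F\in\R$ such that
\begin{equation}\label{eq:cF}
N_2\big(\Pi_R(F-c_F\sigma)\big)=o(R^{-1/8}).
\end{equation}
\end{lem}

\subsection{Proof of Lemma~\ref{lem:markov}}
Let $r\le R$ be integers. For $x\in\Lambda_R$, let $F_x$ be a bounded centered function of $Z|_{x+\Lambda_r}$ with $\|F_x\|_p\le1$. We first show that
\begin{equation}\label{eq:lattice}
\Big\|R^{-d}\sum_{x\in\Lambda_R}F_x\Big\|_p\lesssim(r/R)^\beta.
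\end{equation}
Let $F_x^0:=F_x$. For $j\ge1$, let $F_x^j$ be the conditional expectation of $F_x$ given $Z$ outside $x+\Lambda_{2^jr}$. Then $\|F_x^j\|_p\lesssim2^{-j\beta}$. By the Markov property, $F_x^j-F_x^{j+1}$ depends only on $Z|_{x+\Lambda_{2^{j+1}r+1}}$. It has zero mean given $Z$ outside $x+\Lambda_{2^{j+1}r}$. As $x$ runs over a residue class modulo $2^{j+3}r$, these variables are therefore martingale differences. Choose $J$ with $2^Jr\simeq R$. Burkholder's inequality in each class bounds the left-hand side of~\eqref{eq:lattice} by
\[C\sum_{j<J}(2^jr/R)^{d/2}2^{-j\beta}+C2^{-J\beta}\lesssim(r/R)^\beta.\]

Now let $F\in\Ld^\infty(\F_r)$. The field $\E[F(x)|\vartheta]$ is $\Z^d$-periodic, so $\Pi_R$ maps it to the constant $\E[F]$ for $R\ge1$. Conditionally on $\vartheta$, split the integral defining $\Pi_R(F-\E[F|\vartheta])$ according to the value $x$ of $\lfloor\cdot+\vartheta\rfloor$. The term with index $x$ is a centered function of $Z|_{x+\Lambda_{r+2}}$. Its conditional $\Ld^p$ norm is $\lesssim R^{-d}\jb{x/R}^{-d-1}\|F\|_p$. Applying~\eqref{eq:lattice} on cubes of size $R$ and summing gives~\eqref{eq:E}.\qed

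\subsection{Proof of Lemma~\ref{lem:ising}}
The first step uses a standard coupling; see~\cite{Alexander}. The second adapts Kesten's construction of the incipient infinite cluster~\cite{Kesten}.

\step1 Proof of~\eqref{eq:onept}.\\
Let $A,B$ be disjoint sets of vertices of a finite graph. Given arbitrary spins on $A$, the FK configuration $\omega$ has the law wired on $A$, conditioned on a decreasing event: no open path joins opposite spins of $A$. Let $\omega^+$ have the unconditioned wired law, which corresponds to plus spins on $A$. Reveal one by one the edges touching the $\omega^+$-cluster of $A$. By the FKG inequality, this can be done while keeping $\omega\le\omega^+$. At the end, both configurations have the free law outside that cluster, so the spins can be made to agree there. The two laws of $\sigma|_B$ are thus within total variation distance $\mathbb P[A\lra B\text{ in }\omega^+]$.

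Apply this to $\Lambda_r$ and the complement of $\Lambda_\rho$, in both orders, in a large box, and pass to infinite volume. By~(F2), the map $F\mapsto\E[F\,|\,\sigma|_{\Z^2\setminus\Lambda_\rho}]-\E[F]$ on functions of $\sigma|_{\Lambda_r}$ has norm $\lesssim(r/\rho)^{1/8}$ on $\Ld^\infty$, and so does its adjoint. The Riesz--Thorin theorem gives~\eqref{eq:onept}.

\step2 A ratio limit.\\
Fix a box $\Lambda\ni0$ and an odd function $H$ of $\sigma|_\Lambda$. For a simple circuit $\ell$ surrounding $\Lambda$, let $\phi_\ell$ be the FK measure inside $\ell$ with wired boundary conditions. Let $m_H(\ell)$ be the expectation of $H$ with plus spins on $\ell$. Set $m(\ell):=m_{\sigma_0}(\ell)=\phi_\ell(0\lra\ell)$ and $h:=m_H/m$. We claim that $h(\ell)$ has a limit as $\operatorname{dist}(0,\ell)\uparrow\infty$.

Since $H$ is odd, its mean given the FK configuration vanishes unless $\Lambda\lra\ell$. By the FKG inequality, $\phi_\ell(\Lambda\lra\ell)\lesssim m(\ell)$, so $h$ is bounded. Fix $L\ge2$, let $n$ be large, and set $k:=Ln$. Let $\ell$ surround $\Lambda_{8k}$. Let $\ell'$ be the outermost open circuit in $\Lambda_k$ surrounding $\Lambda_n$. Its absence is a decreasing event, of probability $\lesssim L^{-c}$ by~(F1). Condition on $\ell'$ and its exterior, and use the FKG inequality when $\ell'$ is absent. We find
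\[m_H(\ell)=\phi_\ell\big[m_H(\ell')\mathbf 1_{\ell'\lra\ell}\big]+O(L^{-c})\,m(\ell).\]
Dividing by $m(\ell)$, this becomes
\begin{equation}\label{eq:harm}
h(\ell)=\phi_\ell\big[h(\ell')\mathbf 1_{\ell'\text{ exists}}\,\big|\,0\lra\ell\big]+O(L^{-c}).
\end{equation}

For any configuration $\varpi$ in $\Lambda_k$, we have with universal constants
\begin{equation}\label{eq:doeblin}
\phi_\ell(\varpi,\,0\lra\ell)\simeq\phi(\varpi,\,0\lra\partial\Lambda_{2k})\,\phi_\ell(\partial\Lambda_{4k}\lra\ell).
\end{equation}
The upper bound follows from inclusion of events and~(F1). For the lower bound, condition on $\varpi$. The two connections are joined if there are open circuits in $\Lambda_{2k}\setminus\Lambda_k$ and in $\Lambda_{8k}\setminus\Lambda_{4k}$, and an open crossing of $\Lambda_{8k}\setminus\Lambda_k$. These three events have probability $\gtrsim1$. The FKG inequality and~(F1) then give the lower bound.

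By~\eqref{eq:doeblin}, the laws of $\varpi$ under the measures $\phi_\ell(\cdot\,|\,0\lra\ell)$ are mutually comparable. Their total variation distances are thus at most $1-c$, with $c>0$ independent of $L$. Let $o_n$ be the oscillation of $h$ over circuits surrounding $\Lambda_n$. Then~\eqref{eq:harm} gives $o_{8Ln}\le(1-c)o_n+CL^{-c}$. Letting $n\uparrow\infty$ and then $L\uparrow\infty$ proves the claim.

\step3 Proof of~\eqref{eq:cF}.\\
Let $A\subset\Lambda$ have odd cardinality, and let $c_A$ be the limit given by Step~2 for $\sigma_A$. Let $H:=\sigma_A-c_A\sigma_0$, and let $H_x$ be its translate by $x$. Then $|m_H(\ell')|\le\delta_nm(\ell')$ for all $\ell'$ surrounding $\Lambda_n$, where $\delta_n\to0$. For $|x|\gg Ln$, define $\ell'$ as above, now under $\phi$. Given the FK configuration, $HH_x$ has zero mean unless $\Lambda\lra x+\Lambda$. The same conditioning as in Step~2 gives
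\begin{align*}
|\E[HH_x]|&\lesssim\phi\big[|m_H(\ell')|\mathbf 1_{\ell'\lra x+\Lambda}\big]+L^{-c}\phi(\Lambda\lra x+\Lambda)\\
&\lesssim(\delta_n+L^{-c})\,\phi(\Lambda\lra x+\Lambda).
\end{align*}
By the FKG inequality and~(F3), $\phi(\Lambda\lra x+\Lambda)\lesssim|x|^{-1/4}$. Hence $\E[HH_x]=o(|x|^{-1/4})$. If $A$ has even cardinality, we set $c_A:=0$. In that case (F4) bounds the covariance of $\sigma_A$ and $\sigma_{A+x}$ by $C|x|^{-1/2}$.

Finally, a bounded local $F$ is a finite sum $F(x)=\sum_Aw_A(x+\vartheta)\,\sigma_{A+\lfloor x+\vartheta\rfloor}$, with $w_A$ bounded and $\Z^2$-periodic. The kernel of $\Pi_R$ is constant on unit cells up to an error $O(1/R)$ in $\Ld^1$. The covariance bounds therefore give~\eqref{eq:cF}, with $c_F:=\sum_Ac_A\int_{[0,1]^2}w_A$.\qed

\subsection{Proof of Theorem~\ref{th:ising}}
Lemmas~\ref{lem:markov} and~\ref{lem:ising} give~\eqref{eq:E} with $\alpha=\beta=\frac18$. By~(F3), and since $|x|^{-1/4}$ has a positive Fourier transform, $N_2(\Pi_R\sigma)\simeq R^{-1/8}$ for large $R$. Apply~\eqref{eq:cF} entrywise to the fields $F_k$ of Theorem~\ref{th:main}(iv). The matrices $c_{F_k}$ then form a Cauchy sequence. Their limit $\boldsymbol c$ is the unique matrix such that
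\[N_2\big(\Pi_R(\Xi^0-\boldsymbol c\,\sigma)\big)=o(R^{-1/8}).\]
The law of $\sigma(\cdot)$ is invariant under the symmetries of the square, and $\Xi^0$ is equivariant because $\chi$ is radial. Hence $\boldsymbol c=c(t)\Id$.

As $2\beta<1$, Theorem~\ref{th:main}(iii) gives $\E[X_\e]=\int g\cdot\nabla\bar u+O(\e^{1/4})$. The $\Ld^2$ statement now follows from Theorem~\ref{th:main}(iv) and dominated convergence in~\eqref{eq:test}. Convergence in law follows from~\cite{CGN}, since~\eqref{eq:test} allows test functions in $W^{1,1}$.

It remains to study $c$. Proposition~\ref{prop:W} applies to $\Bb=-t\sigma\Id$, locally uniformly in the complex disc $|t|<1$. So $t\mapsto\Xi^0\in\Ld^2(\Omega)$ is holomorphic there. By~\eqref{eq:Yav}, the holomorphic functions
\[c_R(t):=\frac{\E[\Pi_R\Xi^0_{11}\,\Pi_R\sigma]}{\E[(\Pi_R\sigma)^2]}\]
are locally bounded, uniformly for large $R$. They converge to $c$ on $(-1,1)$, hence locally uniformly on the disc by Vitali's theorem. Since $T_1=-t\sigma+O(t^2)$ and $Q_{r,2r}=O(t^2)$, the derivative of $\Xi^0$ at $t=0$ is $(P_1\sigma)\Id$. As $\Pi_RP_1=\Pi_R$, we get $c_R'(0)=1$, and therefore $c'(0)=1$.\qed

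\begin{thebibliography}{99}

\bibitem{Alexander} K.~S. Alexander. On weak mixing in lattice models. \emph{Probab. Theory Related Fields} 110, 1998.

\bibitem{AGK} S.~Armstrong, A.~Gloria, and T.~Kuusi. Bounded correctors in almost periodic homogenization. \emph{Arch. Ration. Mech. Anal.} 222, 2016.

\bibitem{AK} S.~Armstrong and T.~Kuusi. Elliptic homogenization from qualitative to quantitative. arXiv:2210.06488.

\bibitem{AKM} S.~Armstrong, T.~Kuusi, and J.-C. Mourrat. The additive structure of elliptic homogenization. \emph{Invent. Math.} 208, 2017.

\bibitem{BFS} V.~Bach, J.~Fr\"ohlich, and I.~M. Sigal. Renormalization group analysis of spectral problems in quantum field theory. \emph{Adv. Math.} 137, 1998.

\bibitem{Bourgain} J.~Bourgain. On a homogenization problem. \emph{J. Stat. Phys.} 172, 2018.

\bibitem{CGN} F.~Camia, C.~Garban, and C.~M. Newman. Planar Ising magnetization field I. Uniqueness of the critical scaling limit. \emph{Ann. Probab.} 43, 2015.

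\bibitem{CDH} D.~Chelkak, H.~Duminil-Copin, and C.~Hongler. Crossing probabilities in topological rectangles for the critical planar FK-Ising model. \emph{Electron. J. Probab.} 21, 2016.

\bibitem{CHI} D.~Chelkak, C.~Hongler, and K.~Izyurov. Conformal invariance of spin correlations in the planar Ising model. \emph{Ann. of Math.} 181, 2015.

\bibitem{CN} J.~G. Conlon and A.~Naddaf. On homogenization of elliptic equations with random coefficients. \emph{Electron. J. Probab.} 5, 2000.

\bibitem{D} M.~Duerinckx. Non-perturbative approach to the Bourgain--Spencer conjecture in stochastic homogenization. arXiv:2102.06319.

\bibitem{DFG} M.~Duerinckx, J.~Fischer, and A.~Gloria. Scaling limit of the homogenization commutator for Gaussian coefficient fields. \emph{Ann. Appl. Probab.} 32, 2022.

\bibitem{DGO1} M.~Duerinckx, A.~Gloria, and F.~Otto. The structure of fluctuations in stochastic homogenization. \emph{Comm. Math. Phys.} 377, 2020.

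\bibitem{DGO2} M.~Duerinckx, A.~Gloria, and F.~Otto. Robustness of the pathwise structure of fluctuations in stochastic homogenization. \emph{Probab. Theory Related Fields} 178, 2020.

\bibitem{DLP} M.~Duerinckx, M.~Lemm, and F.~Pagano. On Bourgain's approach to stochastic homogenization. arXiv:2406.09909.

\bibitem{DO} M.~Duerinckx and F.~Otto. Higher-order pathwise theory of fluctuations in stochastic homogenization. arXiv:1903.02329.

\bibitem{DHN} H.~Duminil-Copin, C.~Hongler, and P.~Nolin. Connection probabilities and RSW-type bounds for the two-dimensional FK Ising model. \emph{Comm. Pure Appl. Math.} 64, 2011.

\bibitem{GJ} J.~Glimm and A.~Jaffe. \emph{Quantum Physics. A Functional Integral Point of View}. Second edition, Springer, 1987.

\bibitem{GNO} A.~Gloria, S.~Neukamm, and F.~Otto. Quantitative estimates in stochastic homogenization for correlated coefficient fields. \emph{Anal. PDE} 14, 2021.

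\bibitem{GO1} A.~Gloria and F.~Otto. An optimal variance estimate in stochastic homogenization of discrete elliptic equations. \emph{Ann. Probab.} 39, 2011.

\bibitem{GO2} A.~Gloria and F.~Otto. The corrector in stochastic homogenization: optimal rates, stochastic integrability, and fluctuations. arXiv:1510.08290.

\bibitem{GP} K.~Golden and G.~Papanicolaou. Bounds for effective parameters of heterogeneous media by analytic continuation. \emph{Comm. Math. Phys.} 90, 1983.

\bibitem{Grimmett} G.~Grimmett. \emph{The Random-Cluster Model}. Springer, 2006.

\bibitem{Gu} Y.~Gu. High order correctors and two-scale expansions in stochastic homogenization. \emph{Probab. Theory Related Fields} 169, 2017.

\bibitem{GuBal} Y.~Gu and G.~Bal. Random homogenization and convergence to integrals with respect to the Rosenblatt process. \emph{J. Differential Equations} 253, 2012.

\bibitem{GuM} Y.~Gu and J.-C. Mourrat. Scaling limit of fluctuations in stochastic homogenization. \emph{Multiscale Model. Simul.} 14, 2016.

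\bibitem{Kesten} H.~Kesten. The incipient infinite cluster in two-dimensional percolation. \emph{Probab. Theory Related Fields} 73, 1986.

\bibitem{Kozlov} S.~M. Kozlov. The averaging of random operators. \emph{Mat. Sb.} 109, 1979.

\bibitem{Nelson} E.~Nelson. The free Markoff field. \emph{J. Funct. Anal.} 12, 1973.

\bibitem{PV} G.~C. Papanicolaou and S.~R.~S. Varadhan. Boundary value problems with rapidly oscillating random coefficients. In \emph{Random Fields (Esztergom, 1979)}, North-Holland, 1981.

\end{thebibliography}

\end{document}
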